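# Riesz potential gradient estimates and the nonlinear Stein theorem for the fractional $p$-Laplacian

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $1<p<\infty$ and $\beta=sp-p+1>0$. For solutions of $(-\Delta_p)^su=\mu$ we bound $|\nabla u|^{p-1}$ pointwise by the linear Riesz potential of $|\mu|$ of order $\beta$. We deduce that $u\in C^1$ when $\mu\in L^{n/\beta,1}$, and show that the Lorentz index $1$ is optimal for every $p$. The kernel may carry a coefficient with summable mean oscillations.

## 1. Introduction

Throughout, $n\ge2$, $1<p<\infty$, $0<s<1$, and
$$\beta:=sp-p+1>0 .$$
Thus $\beta\in(0,1)$. Put $J(\xi)=|\xi|^{p-2}\xi$ for scalars and vectors. Let $a(x,y)$ be measurable and symmetric, with $\Lambda^{-1}\le a\le\Lambda$. Let $\mu$ be a signed Radon measure on an open set $\Omega\subset\mathbb R^n$. The tail space $L^{p-1}_{sp}$ is $L^{p-1}(\mathbb R^n,(1+|y|)^{-n-sp}dy)$.

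A *weak solution* of $\mathcal L_au=\mu$ in $\Omega$ is a function $u\in W^{s,p}_{\rm loc}(\Omega)\cap L^{p-1}_{sp}$ such that
$$\iint a(x,y)\frac{J(u(x)-u(y))(\varphi(x)-\varphi(y))}{|x-y|^{n+sp}}\,dx\,dy=\int\varphi\,d\mu\qquad\text{for all }\varphi\in C_c^\infty(\Omega).$$
The case $a\equiv1$ is the fractional $p$-Laplacian.

An *approximable solution* is a limit in $L^{p-1}_{sp}$ of weak solutions of $\mathcal L_au_j=\mu_j$, where $\mu_j\rightharpoonup\mu$ and $\limsup|\mu_j|(\overline B)\le|\mu|(\overline B)$ for all closed balls $\overline B\subset\Omega$. This class contains the weak solutions. It also contains the SOLA of Kuusi, Mingione and Sire [KMS], who proved existence for finite measures when $p>2-s/n$; see [NOS] for smaller $p$.

### Previous results

For the $p$-Laplacian, Kuusi and Mingione bounded $|\nabla u|^{p-1}$ by a Riesz potential for $p\ge2$ [KM1], and proved that $L^{n,1}$ data give $C^1$ solutions [KM1, KM2]. Mallick and Sil [MS] extended this nonlinear Stein theorem to coefficients and exponents with summable mean oscillations.

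For nonlocal equations, the best results known to us are the following.

* Riesz potential gradient bounds hold for linear equations with Hölder coefficients (Kuusi, Nowak and Sire [KNS]), and for nonlinearities of linear growth (Diening, Kim, Lee and Nowak [DKLN]). Gradient potential estimates for $p\ne2$ are posed as an open problem in [DKLN, §1.5] and [DN, §1.5].
* Solutions with bounded data are locally Lipschitz (Biswas and Topp [BT]).
* Solutions with $\mu=0$ are $C^{1,\alpha}$ for $2\le p<2/(1-s)$ (Giovagnoli, Jesus and Silvestre [GJS]). The same holds for $p<2$, $\beta>0$, if the solution is globally bounded (Zhang [Z]).
* For $p>2$ and $a\equiv1$, Li and Zhang [LZ] gave a partial answer to the open problem. They bound $|\nabla u(x_0)|$ by the Wolff potential
$$\mathbf W(x_0,R)=\int_0^R\Big(\frac{|\mu|(B_r(x_0))}{r^{n-\beta}}\Big)^{1/(p-1)}\frac{dr}r .$$

The Wolff potential does not reach the Stein space. If $\mu=|x|^{-\beta}|\log|x||^{-t}$ near $0$ with $1<t\le p-1$, then $\mu\in L^{n/\beta,1}$ but $\mathbf W(0,R)=\infty$. For $p<2$ we know of no gradient potential estimate.

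### New results

Let $d\nu=|x-y|^{1-\beta-n}dx\,dy$, a locally finite measure. Let $\pi_{x_0,r}$ be the probability measure on $B_r(x_0)\times\mathbb R^n$ proportional to $\min\{1,r/|x-y|\}\,d\nu$. Define
$$\mathfrak m(x_0,r)=\frac{|\mu|(\overline B_r(x_0))}{r^{n-\beta}},\qquad \omega(x_0,r)=\min_{c\in\mathbb R}\|a-c\|_{L^2(\pi_{x_0,r})},$$
$$\mathbf I(x_0,R)=\int_0^R\mathfrak m(x_0,r)\frac{dr}r,\qquad \mathbf D(x_0,R)=\int_0^R\omega(x_0,r)\frac{dr}r,$$
$$\mathbf T(u;x_0,R)=\inf_{c\in\mathbb R}R^\beta\int_{\mathbb R^n}\frac{|u(y)-c|^{p-1}}{(R+|y-x_0|)^{n+sp}}\,dy .$$
Thus $\mathbf I$ is the truncated Riesz potential of order $\beta$, and $\mathbf D=0$ for the fractional $p$-Laplacian. We write $\langle f\rangle_r$ for the mean of $f$ over $B_r(x_0)$, and usually omit $x_0$.

**Theorem A.** *Let $u$ be an approximable solution, let $B_R(x_0)\subset\Omega$, and suppose that $\mathbf I(x_0,R)$ and $\mathbf D(x_0,R)$ are finite. Then there is an affine function $\ell$ with $\langle|u-\ell|^{p-1}\rangle_r=o(r^{p-1})$ as $r\to0$. Its gradient $\nabla u(x_0):=\nabla\ell$ satisfies*
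$$|\nabla u(x_0)|^{p-1}\le C\exp\big(C\,\mathbf D(x_0,R)\big)\big[\mathbf I(x_0,R)+\mathbf T(u;x_0,R)\big],\qquad C=C(n,p,s,\Lambda).\tag{1.1}$$
*If $\mathbf D(\cdot,1)$ is locally bounded, then $u\in W^{1,q}_{\rm loc}(\Omega)$ whenever $1\le q<n(p-1)/(n-\beta)$, and $\nabla u$ is then the weak gradient.*

For $p>2$ one has $\mathbf I(x_0,R)^{1/(p-1)}\le C\,\mathbf W(x_0,2R)$. By the example above, (1.1) strictly improves the bound of [LZ].

**Theorem B.** *Let $u$ be an approximable solution, and let $\mathbf D(\cdot,r)\to0$ locally uniformly in $\Omega$ as $r\to0$.*

1. *If $\mathbf I(\cdot,r)\to0$ locally uniformly, then $u\in C^1(\Omega)$. In particular, this holds if $\mu\in L^{n/\beta,1}_{\rm loc}(\Omega)$.*
2. *If $\mathfrak m(\cdot,r)+\omega(\cdot,r)=O(r^\sigma)$ locally uniformly for some $\sigma>0$, then $u\in C^{1,\alpha}_{\rm loc}(\Omega)$ with $\alpha=\alpha(n,p,s,\Lambda,\sigma)>0$.*

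Part 2 covers $L^q$ data with $q>n/\beta$. For $\mu=0$ it removes the global boundedness assumption in [Z], an extension left open there.

**Proposition C.** *For $a\equiv1$ there is a weak solution in a ball whose gradient is unbounded near the centre and whose datum lies in $L^{n/\beta,q}$ for every $q>1$.*

### Method

We transfer the idea of [MS], which builds on [KM1, KM2], to nonlocal equations. At each scale the coefficient is frozen at its mean, and the equation is linearized at the current size $\lambda$ of the gradient. The error then takes the summable form $\mathfrak m+\omega\lambda^{p-1}$. For linear equations, summable mean oscillations were used by Dong and Kim [DK].

We measure the excess in units of the flux, as in [BCDKS]. We separate large from bounded slopes, as in [Z, LZ]. The main new tool is Lemma 2, a compactness estimate for measure data that is uniform in the slope. For $p<2$ the linearized kernel is singular along a hyperplane. We handle this with an excess that controls all level hyperplanes of the approximating affine function.

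The constants come from a compactness argument, and we make no claim about their behaviour as $s\to1$.

## 2. Preliminaries

### 2.1. Quoted results

**(F1)** If $\mathcal L_av=0$ weakly in $B_R$, then
$$\|v\|_{L^\infty(B_{R/2})}^{p-1}\le CR^{sp}\int_{\mathbb R^n}|v|^{p-1}(R+|y|)^{-n-sp}dy .$$
This is [DKP, Theorem 1.1]; see also [KKP]. The local $L^p$ mean there is lowered to $L^{p-1}$ by the usual covering and interpolation argument.

**(F2)** If $\mathcal L_1v=0$ weakly in $B_R$, then $\operatorname{Lip}(v;B_{R/8})^{p-1}\le C\,\mathbf T(v;R)$. This is [BT, Theorems 1.1 and 2.1] combined with (F1).

**(F3)** A globally Lipschitz weak solution of $\mathcal L_1v=0$ in $\mathbb R^n$ is affine. For $p<2$ this is the Liouville theorem of [Z, §4]. For $p\ge2$, rescaling [GJS, Theorem 1.1] gives $[\nabla v]_{C^\alpha(B_R)}\le CR^{-\alpha}\operatorname{Lip}(v)$ for all $R$, which implies it.

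**(F4)** Let $\mathcal K(z)=k(z/|z|)|z|^{-n-1-\beta}$, with $k$ even, integrable and a.e. positive on the sphere. Suppose $v$ is smooth, $|v(x)|\le C(1+|x|)^{1+\beta/2}$, and
$$\int\big(v(x+z)+v(x-z)-2v(x)\big)\mathcal K(z)\,dz=0\qquad\text{for all }x.\tag{2.1}$$
Then $v$ is affine [RS, Theorem 2.1].

### 2.2. Elementary facts

Write $Du(x,y)=(u(x)-u(y))/|x-y|$ and $\theta=(x-y)/|x-y|$. The left side of the weak formulation is $\iint aJ(Du)D\varphi\,d\nu$. By mollification, a weak solution satisfies
$$\Big|\iint aJ(Du)D\varphi\,d\nu\Big|\le\|\varphi\|_\infty|\mu|(B)\tag{2.2}$$
for every bounded $\varphi\in W^{s,p}(\mathbb R^n)$ with compact support in an open ball $B\Subset\Omega$. For affine $\ell$ we have $\iint J(D\ell)D\varphi\,d\nu=0$, by integrating first with $x-y$ fixed. Also
$$\pi_r\le(R/r)^{n+1}\pi_R\qquad(r\le R).\tag{2.3}$$

Let $T_k$ be truncation at the levels $\pm k$. For $b,t\ge0$ put
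$$g_b(t)=(b+t)^{p-2}t,\qquad p_-=\min\{1,p-1\},\qquad p_+=\max\{1,p-1\}.$$
The function $g_b$ is increasing, and we use the following standard facts.

* **(G1)** $\tau^{p_-}g_b(t)\le g_b(\tau t)\le\tau^{p_+}g_b(t)$ for $\tau\ge1$. Hence $g_b(t+t')\le C(g_b(t)+g_b(t'))$.
* **(G2)** $|J(\xi+\zeta)-J(\xi)|\simeq g_{|\xi|}(|\zeta|)$.
* **(G3)** For $\tau>0$, $g_{\tau b}(t)$ lies between $g_b(t)$ and $\tau^{p-2}g_b(t)$. Also $g_b(t)\simeq g_{b'}(t)$ if $|b-b'|\le t$.
* **(G4)** $t^{p-1}\le\varepsilon b^{p-1}+C\varepsilon^{-C}g_b(t)$ for $0<\varepsilon\le1$.

Since $p-2>-1$, (G3) gives, for $p<2$ and affine $\ell$,
$$\sup_{c\in\mathbb R}\big\langle g_{|\ell-c|/r}(t)\big\rangle_r\le Cg_{|\nabla\ell|}(t).\tag{2.4}$$

### 2.3. The excess

For $u\in L^{p-1}_{sp}$ and affine $\ell$ define
$$e(r,\ell)=\begin{cases}\big\langle g_{|\nabla\ell|}(|u-\ell|/r)\big\rangle_r,&p\ge2,\\[3pt] r^{1-p}\displaystyle\sup_{c\in\mathbb R}\big\langle|J(u-c)-J(\ell-c)|\big\rangle_r,&p<2,\end{cases}$$
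$$E(r,\ell)=\sum_{i\ge0}2^{-i\beta}e(2^ir,\ell),\qquad \mathbf E(r)=\inf_\ell E(r,\ell).$$
For two affine functions put
$$\Delta_r(\ell,\ell')=g_{|\nabla\ell|}\Big(|\nabla\ell-\nabla\ell'|+\frac{|\ell(x_0)-\ell'(x_0)|}r\Big).$$
By (G3) and (G2), $\Delta_r(\ell',\ell)\simeq\Delta_r(\ell,\ell')\ge c|J(\nabla\ell)-J(\nabla\ell')|$.

**Lemma 1.**

(a) $\langle g_{|\nabla\ell|}(|u-\ell|/r)\rangle_r\le Ce(r,\ell)$ and $E(r,\ell)\simeq E(2r,\ell)$. For constants $c$,
$$E(r,c)\simeq r^\beta\int|u-c|^{p-1}(r+|y-x_0|)^{-n-sp}dy.$$

(b) $E(r,\ell')\le C\big(E(r,\ell)+\Delta_r(\ell,\ell')\big)$ and $\Delta_r(\ell,\ell')\le C\big(E(r,\ell)+E(r,\ell')\big)$.

(c) $E(r,\ell)$ and $\mathbf E(r)$ are continuous in $u\in L^{p-1}_{sp}$. The infimum is attained, and any minimizer $\ell$ satisfies $\mathbf E(r)+|\nabla\ell|^{p-1}\simeq\mathbf T(u;r)$.

*Proof.* (a) For the first claim when $p<2$, take $c=\ell(x_0)$ and use (G2), (G3). The second follows from $e(r,\ell)\le Ce(2r,\ell)$. For the third, sum the relation $e(\rho,c)\simeq\rho^{1-p}\langle|u-c|^{p-1}\rangle_\rho$ over $\rho=2^ir$. When $p<2$ this relation uses
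$$|J(\xi)-J(\zeta)|\le2|\xi-\zeta|^{p-1}.\tag{2.5}$$

(b) Let $t$ be the argument of $g$ in $\Delta_r$. Then $|\ell-\ell'|\le tr$ on $B_r$, and so $e(r,\ell')\le C(e(r,\ell)+\Delta_r)$. For $p\ge2$ this follows from (G1) and (G3). For $p<2$ it follows from the triangle inequality and (2.4). Now sum over scales, using $\Delta_\rho\le\Delta_r$ for $\rho\ge r$.

Conversely, $|\ell-\ell'|\ge ctr$ on a fixed fraction of $B_r$. One of $|u-\ell|$ and $|u-\ell'|$ is at least $ctr/2$ on half of that set. Apply (a) and (G3).

(c) $E$ is jointly continuous in $(u,\ell)$. For $p<2$ this follows from (2.5). For $p\ge2$ it follows from dominated convergence, since $g_b(t)\le C(b^{p-1}+t^{p-1})$. By (b), $\Delta_r(0,\ell)\le C(E(r,0)+E(r,\ell))$. Hence almost minimizers stay bounded when $u$ stays bounded, which gives attainment and continuity of $\mathbf E$. The last claim follows from (a) and (b), comparing $\ell$ with an arbitrary constant and with $\ell(x_0)$. ∎

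**Scaling.** Replace $u$ by $u(x_0+rx)/(rt)$ and rescale $a,\mu,\ell$ accordingly. At corresponding radii, this multiplies $E$, $\mathfrak m$ and $|\nabla\ell|^{p-1}$ by $t^{1-p}$ and preserves $\omega$. Rotations are also allowed.

## 3. Estimates uniform in the slope

Let $x_0=0$, let $\nabla\ell=\lambda\mathbf e_n$ with $\lambda\ge0$, and let $\bar a\in[\Lambda^{-1},\Lambda]$. Put
$$M=(1+\lambda)^{p-2},\qquad h=\frac{g_\lambda}M,\qquad w=u-\ell,$$
$$\Psi=\frac{J(Du)-J(D\ell)}M,\qquad F=\frac{(a-\bar a)J(D\ell)}M .$$
Then $h(1)=1$, $|F|\le(1+\lambda)|a-\bar a|$, and $\Psi$ has the sign of $Dw$. The equation becomes
$$\iint(a\Psi+F)D\varphi\,d\nu=\frac1M\int\varphi\,d\mu.\tag{3.1}$$
By (G2) and (G3),
$$|\Psi|\le C(1+|\theta_n|^{p-2})h(|Dw|),\qquad |\Psi|\ge c\,h(|Dw|)\ \text{ if }|\theta_n|\ge\tfrac12\text{ or }p<2.\tag{3.2}$$

We first bound the tails. For $x\in B_\rho$,
$$\rho^{1-p}\big\langle|J(u-u(x))-J(\ell-\ell(x))|\big\rangle_\rho\le C\big(e(\rho,\ell)+g_\lambda(|w(x)|/\rho)\big).$$
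For $p\ge2$ this follows from (G1)–(G3). For $p<2$, insert $J(\ell-u(x))$ and use the definition of $e$ and (2.4). Summing over $\rho=2^iR$ gives, for $x\in B_R$ and $0<d\le1$,
$$\int_{|y-x|>dR}\frac{|\Psi(x,y)|}{|x-y|^{n+\beta}}dy\le Cd^{-n-sp}R^{-\beta}\Big(\frac{E(R,\ell)}M+h\Big(\frac{|w(x)|}R\Big)\Big).\tag{3.3}$$

Put $h_c(y,t)=h(t)$ if $p\ge2$, and $h_c(y,t)=g_{|\ell(y)-c|}(t)/M$ if $p<2$. In both cases
$$e(1,\ell)/M\simeq\sup_c\int_{B_1}h_c(y,|w|)\,dy.$$
Let $S_k=\{x\in B_4:|w(x)|>k\}$, and write $B^2=B\times B$.

**Lemma 2.** *Let $u$ be a weak solution in a neighbourhood of $\overline B_4$, and suppose*
$$\frac{E(4,\ell)+|\mu|(B_4)}M+(1+\lambda)\|a-\bar a\|_{L^2(\pi_4)}\le K .$$
*There are $\kappa=\kappa(n,p,s)>0$ and $C=C(n,p,s,\Lambda,K)$, both independent of $\lambda$, such that for all $k\ge1$:*

(i) $\displaystyle\iint_{B_2^2}|\Psi||DT_kw|\,d\nu\le Ck$;

(ii) $\displaystyle\iint_{B_2^2\cap\{|Dw|>k\}}|\Psi|\,d\nu\le Ck^{-\kappa}$;

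(iii) $\displaystyle\sup_c\int_{B_1\cap S_k}h_c(y,|w|)\,dy\le Ck^{-\kappa}$.

*Proof.* By Lemma 1(a),
$$\int_{B_4}h(|w|)\le C_0,\qquad |S_k|\le C_0/h(k).\tag{3.4}$$
Let $\Phi(\rho)=\iint_{B_\rho^2}|\Psi|\,d\nu$. This is finite for $\rho\le4$, since $u\in W^{s,p}(B_4)$. Fix $2\le\rho<\rho'\le4$ and set
$$d=(\rho'-\rho)/3,\qquad H=d^{-n-sp}(1+\Phi(\rho'))\ge1 .$$

*Step 1: truncated energy.* We have the pointwise bound
$$|F||DT_kw|\le\frac1{2\Lambda}|\Psi||DT_kw|+C(1+\lambda)^2|a-\bar a|^2.\tag{3.5}$$
Indeed, suppose $|F|>|\Psi|/(2\Lambda)$ and put $b=|D\ell|$. Then $g_b(|Dw|)\le C|a-\bar a|b^{p-1}$. As $a$ is bounded, this first gives $|Dw|\le Cb$, and then $|Dw|\le C|a-\bar a|b$. Since $|DT_kw|\le|Dw|$, (3.5) follows.

As in [BG], we test with a truncation. Take a cutoff $\eta$ equal to $1$ on $B_{\rho+d}$, supported in $B_{\rho+2d}$, with $|\nabla\eta|\le C/d$. For $\varphi=\eta T_kw$, the left side of (3.1) is at most $Kk$, by (2.2).

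On $B_{\rho'}^2$ write $D\varphi=\eta(x)DT_kw+T_kw(y)D\eta$. The second term contributes at most $Ckd^{-1}(\Phi(\rho')+1)$. Outside $B_{\rho'}^2$, $D\varphi$ vanishes unless one point lies in $\operatorname{supp}\eta$ and $|x-y|\ge d$. By (3.3), (3.4) and $\|F\|_{L^1(\pi_4)}\le K$, these pairs contribute at most $Ckd^{-n-sp}$. Using $\Psi\,DT_kw\ge0$ and (3.5), we obtain
$$\iint_{B_{\rho+d}^2}|\Psi||DT_kw|\,d\nu\le CkH.\tag{3.6}$$

*Step 2: level sets.* Define $r$ by $|B_r|=2C_0/h(k)$, so that $r\le Ck^{-p_-/n}$. Suppose first that $4r\le d$, and let $x\in S_{2k}\cap B_\rho$. At least half of the ball $B_r(x+3r\mathbf e_n)\subset B_{\rho+d}$ lies outside $S_k$. For $y$ in that half,
$$|\theta_n|\ge\tfrac12,\qquad|x-y|\le4r\le1,\qquad|T_{2k}w(x)-T_{2k}w(y)|\ge k.$$
In particular $|\Psi|\ge c\,h(k)$. Hence (3.6) at level $2k$ gives
$$h(k)|S_{2k}\cap B_\rho|\le CHr^\beta .$$
If $4r>d$, then $Hr^\beta\ge c$ and the same bound follows from (3.4). Take the geometric mean of this bound and (3.4). With $\gamma=p_-\beta/(2n)$ we get
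$$h(k)|S_{k/2}\cap B_\rho|\le CH^{1/2}k^{-\gamma}\qquad(k\ge1).\tag{3.7}$$
Here we used (G1) for $k\ge4$; for $k\le4$ the bound is trivial.

*Step 3: the flux.* Split $B_\rho^2$ into sets $Z_k$, $k=1,2,4,\dots$. On $Z_1$ the quantity $\max\{|w(x)|,|w(y)|\}$ is at most $1$, and on $Z_k$, $k\ge2$, it lies in $(k/2,k]$. On $Z_k$ we have $Dw=DT_kw$.

Let $\tau\ge1$. Where $|Dw|>\tau k$ use (3.6). Elsewhere use the upper bound in (3.2), whose angular factor is integrable, and (3.7). For $k=1$ use $|B_\rho|\le C$ in place of (3.7). This gives
$$\iint_{Z_k}|\Psi|\,d\nu\le CH/\tau+C\tau^{p_+}H^{1/2}k^{-\gamma}.$$
Choose $\tau^{1+p_+}=H^{1/2}k^\gamma$ and put $\epsilon=1/(2+2p_+)$. Then
$$\iint_{Z_k}|\Psi|\,d\nu\le CH^{1-\epsilon}k^{-2\epsilon\gamma}.\tag{3.8}$$
Summing in $k$ and using Young's inequality,
$$\Phi(\rho)\le CH^{1-\epsilon}\le\tfrac12\Phi(\rho')+C(\rho'-\rho)^{-C}.$$
The iteration lemma [G, Lemma 6.1] gives $\Phi(3)\le C$.

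From now on take $\rho=2$ and $\rho'=3$, so that $H\le C$. Then (3.6) gives (i). For dyadic $l$, (i) and (3.8) bound the integral in (ii) by $Cl/k+Cl^{-2\epsilon\gamma}$. Taking $l\simeq\sqrt k$ proves (ii).

*Step 4: proof of (iii).* By summing over the levels $2^ik$, it suffices to show that
$$\int_{B_1\cap S_k}h_c(y,k)\,dy\le Ck^{-\gamma p_-}.\tag{3.9}$$
If $p\ge2$ or $k\ge\lambda$, then $h_c(y,k)\le Ch(k)$ and (3.7) applies.

So let $p<2$ and $1\le k<\lambda$. Then $h(t)\simeq t$ for $0\le t\le\lambda$, and (3.4) gives $\|T_kw\|_{L^2(B_4)}^2\le Ck$. Let $k/\lambda\le r\le1/8$. If $|x-y|<4r$, then (3.2) gives
$$|\Psi||DT_kw|\ge cr^{-2}|T_kw(x)-T_kw(y)|^2,$$
because $|T_kw(x)-T_kw(y)|/(4r)\le\lambda$. Let $\psi=\eta T_kw$, where now $\eta$ is a cutoff between $B_1$ and $B_{3/2}$. By (i) and the $L^2$ bound,
$$\int_{|z|<4r}\|\psi(\cdot+z)-\psi\|_2^2\,dz\le Ckr^{n+1+\beta}.$$
Put $f(t)=\|\psi(\cdot,t)\|_{L^2(\mathbb R^{n-1})}$. Then $\|f(\cdot+z_n)-f\|_2\le\|\psi(\cdot+z)-\psi\|_2$. Integrating over $|z'|<r$ and $|z_n|<3r$ gives
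$$\iint_{|t-t'|<3r}|f(t)-f(t')|^2\,dt\,dt'\le Ckr^{2+\beta}.$$

Write $\ell(y)-c=\lambda(y_n-c')$, and let $Y(r)^2$ be the mean of $f^2$ on $(c'-r,c'+r)$. By Minkowski's inequality, $Y(r)\le Y(2r)+C(kr^\beta)^{1/2}$. Also $Y(r)^2\le Ck$ for $r\ge1/8$. Summing, we find $Y(r)^2\le Ck$ for all $r\ge k/\lambda$. Together with (3.7), this yields
$$k\,\big|B_1\cap S_k\cap\{|y_n-c'|<r\}\big|\le C\min\{r,k^{-\gamma}\}\qquad(r\ge k/\lambda).$$
Finally, $h_c(y,k)\le Ck(|y_n-c'|+k/\lambda)^{p-2}$. Summing over $r=2^ik/\lambda$, $i\ge0$, bounds the integral in (3.9) by
$$C\sum_r r^{p-2}\min\{r,k^{-\gamma}\}\le Ck^{-\gamma(p-1)}.\qquad∎$$

## 4. The linearized decay estimate

**Proposition 3.** *There are $N\in\mathbb N$ and $\delta>0$, depending only on $n,p,s,\Lambda$, with the following property. Let $u$ be an approximable solution, $\overline B_{2^Nr}\subset\Omega$, $M>0$, and let $\ell$ be affine. Suppose that*
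$$E(r,\ell)<M,\qquad \mathbf E(2^ir)<M\quad(1\le i\le N),$$
$$\mathfrak m(2^Nr)+\omega(2^Nr)\big(|\nabla\ell|^{p-1}+M\big)<\delta M .$$
*Then $\mathbf E(r)\le M/4$.*

*Proof.* The hypotheses are strict, so by Lemma 1(c) it suffices to treat weak solutions. Rescale with the $t$ for which $g_{|\nabla\ell|}(t)=M$, rotate, and subtract a constant. We may then assume
$$x_0=0,\qquad r=1,\qquad\ell=\lambda x_n,\qquad M=(1+\lambda)^{p-2}.$$

Call a sequence $(u_j,a_j,\mu_j,\lambda_j)$ of such normalized data *bad* if its $j$-th term satisfies the hypotheses with $N=j$ and $\delta=2^{-j(n+2)}$, but violates the conclusion. We must show that no bad sequence exists.

Given one, use the notation of Section 3, with $\bar a_j$ the mean of $a_j$ with respect to $\pi_{2^j}$. We have $(\lambda_j^{p-1}+M_j)/M_j\simeq1+\lambda_j$. Hence, by (2.3), for every fixed $R\ge1$,
$$|\mu_j|(B_R)/M_j\to0,\qquad(1+\lambda_j)\|a_j-\bar a_j\|_{L^2(\pi_R)}\to0.\tag{4.1}$$
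We pass to subsequences freely, and assume $\bar a_j\to\bar a$ and $\lambda_j\to\lambda\in[0,\infty]$.

*Step 1: growth.* We claim that
$$E_j(R,\ell_j)\le CR^{\beta/2}M_j\qquad(R=2^i,\ 0\le i\le j).\tag{4.2}$$
Fix $j$ and let $L_0=\ell_j$. For $i\ge1$ let $L_i$ minimize $E_j(2^i,\cdot)$. By Lemma 1, $\Delta_{2^i}(L_i,L_{i+1})\le CM_j$ for $i<j$. Hence $|J(\nabla L_i)-J(\nabla L_0)|\le CiM_j$.

By (G1) and (G2), $|\nabla L_i-\nabla L_0|\le C(1+i)^C$. Therefore $M_j\le C(1+i)^Cg_{|\nabla L_i|}(1)$, and the bound on $\Delta_{2^i}$ gives $|L_{i+1}(0)-L_i(0)|\le C2^i(1+i)^C$. Summing, we get $\Delta_{2^i}(L_0,L_i)\le C(1+i)^CM_j$. Now Lemma 1(b) gives (4.2).

Consequently, for each fixed dyadic $R\ge1$ and all large $j$, Lemma 2 applies to $u_j(Rx)/R$ with $K$ independent of $j$.

*Step 2: compactness.* By Lemma 2(i) and (3.2),
$$\iint_{B_2^2\cap\{|\theta_n|\ge1/2\}}|DT_kw_j|\,d\nu\le Ck .$$
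So for $r\le1/4$, the mean of $T_kw_j$ over $B_r(x+3r\mathbf e_n)$ differs from $T_kw_j(x)$ by at most $Ckr^\beta$ in $L^1(B_1)$. For fixed $k$ and $r$ these means are uniformly bounded and uniformly Lipschitz in $x$. Hence $(T_kw_j)_j$ is precompact in $L^1(B_1)$, and by (3.4), $(w_j)$ is precompact in measure. The same holds at every scale. We may therefore assume that $w_j\to w$ a.e. in $\mathbb R^n$, with $w$ finite a.e.

It follows that $\Psi_j\to\Psi$ a.e., where
$$\Psi=\begin{cases}(p-1)|\theta_n|^{p-2}Dw,&\lambda=\infty,\\ (1+\lambda)^{2-p}\big(J(\lambda\theta_n+Dw)-J(\lambda\theta_n)\big),&\lambda<\infty.\end{cases}$$
By Lemma 2(ii), (3.2) and Vitali's theorem, the convergence holds in $L^1_{\rm loc}(\nu)$. By (3.3) and (4.2), for dyadic $1\le\rho\le R\le2^j$,
$$\int_{B_\rho}\int_{|y-x|>R}|\Psi_j||x-y|^{-n-\beta}\,dy\,dx\le C_\rho R^{-\beta/2}.$$
By Fatou's lemma, $\Psi$ satisfies the same bound. Using (4.1), we can pass to the limit in (3.1):
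$$\iint\Psi\,D\varphi\,d\nu=0\qquad\text{for all }\varphi\in C_c^\infty(\mathbb R^n).\tag{4.3}$$
This integral converges absolutely.

*Step 3: $w$ cannot be affine.* Suppose it is, and put $\ell_j'=\ell_j+w$. Then $w_j':=u_j-\ell_j'\to0$ a.e., and $1+|\nabla\ell_j'|\simeq1+\lambda_j$. By Lemma 1(b), (4.2) also holds for $\ell_j'$. The constants now depend on $w$, but not on $j$. So, after a rotation, Lemma 2 applies with $\ell_j'$ at each scale.

Consider $e_j(1,\ell_j')/M_j$. By Lemma 2(iii), the set $\{|w_j'|>k\}$ contributes at most $Ck^{-\kappa}$. By (G3), on the complement
$$h_c(y,|w_j'|)\le W_{j,c}(y)\max\{|T_kw_j'|^{p_-},|T_kw_j'|^{p_+}\}.$$
Here $W_{j,c}=1$ if $p\ge2$ or $\nabla\ell_j'=0$. Otherwise $W_{j,c}(y)=1+\operatorname{dist}(y,\{\ell_j'=c\})^{p-2}$. These weights are bounded in $L^t(B_1)$ for some $t>1$, uniformly in $j$ and $c$. By Hölder's inequality and bounded convergence, the contribution of the complement tends to zero uniformly in $c$.

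Thus $e_j(1,\ell_j')/M_j\to0$. In the same way $e_j(2^i,\ell_j')/M_j\to0$ for every $i$. Since
$$E_j(1,\ell_j')=\sum_{i<I}2^{-i\beta}e_j(2^i,\ell_j')+2^{-I\beta}E_j(2^I,\ell_j'),$$
we get $\limsup_j\mathbf E_j(1)/M_j\le C2^{-I\beta/2}$ for every $I$. This contradicts $\mathbf E_j(1)>M_j/4$.

*Step 4: no bad sequence has $\lambda=\infty$.* Let $q=(2-p)_+$ and $\mathcal K(z)=|z_n/|z||^{p-2}|z|^{-n-1-\beta}$. By (4.2) and Fatou's lemma,
$$\sup_{c\in\mathbb R}\Big\langle\Big|\frac{y_n-c}R\Big|^{-q}|w|\Big\rangle_R\le CR^{1+\beta/2}\qquad(R\ge1).\tag{4.4}$$
Let $v$ be a mollification of $w$. It also satisfies (4.4). Testing (4.3) with translates of the mollifier and using Fubini's theorem shows that $v$ solves (2.1).

To bound $v$ pointwise we use a maximum principle argument in the style of [CS]. For $R\ge1$ let $v_R(x)=R^{-1-\beta/2}v(Rx)$. This function satisfies (2.1) and (4.4), uniformly in $R$. Hence
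$$\int_{|z|>r}|v_R(x+z)|\mathcal K(z)\,dz\le Cr^{-n-1-\beta}\qquad(x\in B_1,\ 0<r\le1).$$
Let $\bar x$ maximize $(1-|x|^2)^n|v_R(x)|$ on $\overline B_1$. We may assume that the maximum is positive and that $V=v_R(\bar x)>0$. Put $d=1-|\bar x|$. By maximality, for $|z|\le d/2$,
$$v_R(\bar x+z)+v_R(\bar x-z)-2V\le CV|z|^2/d^2.$$
Splitting (2.1) at $|z|=r\le d/2$ gives
$$0\le CVd^{-2}r^{1-\beta}-cVr^{-1-\beta}+Cr^{-n-1-\beta}.$$
Taking $r$ to be a small multiple of $d$ yields $V\le Cd^{-n}$. So $|v_R|\le C$ on $B_{1/2}$, that is, $|v(x)|\le C(1+|x|)^{1+\beta/2}$.

By (F4), $v$ is affine. The mollifier was arbitrary, so $w$ is affine. This contradicts Step 3.

Since $\lambda_j^{p-1}/M_j\le1+\lambda_j$, we have proved:

> $(\ast)$ There are $N_0,\delta_0,K_0$ such that the proposition holds with $N_0,\delta_0$ under the extra hypothesis $|\nabla\ell|^{p-1}\ge K_0M$.

*Step 5: no bad sequence has $\lambda<\infty$.* Put $U=\lambda x_n+w$ and $M=(1+\lambda)^{p-2}$. By Lemma 2(iii), the functions $|u_j|^{p-1}$ are locally equi-integrable. By (4.2) and Lemma 1,
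$$\int_{|y|>R}|u_j|^{p-1}|y|^{-n-sp}dy\le CR^{-\beta/2}\qquad(1\le R\le2^j).$$
So $u_j\to U$ in $L^{p-1}_{sp}$. Hence the excesses $E_i:=\mathbf E(2^i)$ of $U$ satisfy $E_i\le M$ for all $i\ge0$.

*(a) $U$ is a weak solution of $\mathcal L_1U=0$ in $\mathbb R^n$.* Fix $R$. Let $v_j$ be the weak solution of $\mathcal L_{a_j}v_j=0$ in $B_R$ with $v_j=u_j$ outside $B_R$ (see [KKP]), and put $z_j=u_j-v_j$. Test both equations with $T_kz_j/k$, using (2.2), and subtract. The integrand is nonnegative. Keep only $x\in B_R$ and $y\in B_{3R}\setminus B_{2R}$, and let $k\to0$. This gives
$$\int_{B_R}\int_{B_{3R}\setminus B_{2R}}g_{|u_j(x)-u_j(y)|}(|z_j(x)|)\,dy\,dx\le C_R|\mu_j|(B_{2R})\to0 .$$
By (G4), $z_j\to0$ in $L^{p-1}$. So $v_j\to U$ in $L^{p-1}_{sp}$, and (F1) shows that $U$ is bounded in $B_{R/2}$.

Thus $w$ is locally bounded. Apply Fatou's lemma to Lemma 2(i) at each scale, with $k$ large. It gives $|\Psi||Dw|\in L^1_{\rm loc}(\nu)$. Since $|Dw|^p\le\lambda^p+CM|\Psi||Dw|$, we get $U\in W^{s,p}_{\rm loc}$. Now (4.3) is the weak formulation for $U$.

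*(b) $U$ is globally Lipschitz.* Let $A_i$ be the gradient of a minimizer for $E_i$. By Lemma 1,
$$|J(A_{i+1})-J(A_i)|\le CE_i\le CM.$$
Call $i$ *steep* if $|A_i|^{p-1}>K_0M$. For steep $i$, apply $(\ast)$ to $U$, with $M$ replaced by any number slightly above $\max_{i\le l\le i+N_0}E_l$. We get $E_i\le\frac14\max_{i\le l\le i+N_0}E_l$, and hence
$$E_i\le\tfrac14\max_{i<l\le i+N_0}E_l .$$

Let $I$ be steep, and let $I'\ge0$ be minimal such that $I',\dots,I$ are all steep. Downward induction gives $E_i\le M4^{-(I-i)/N_0}$ for $i\ge I'$. Summing, $|J(A_I)-J(A_{I'})|\le CM$. Either $I'=0$ or $I'-1$ is not steep. In both cases
$$|A_I|^{p-1}\le|A_0|^{p-1}+(K_0+C)M.$$
So the $A_i$ are bounded, and by Lemma 1(c) so is $\mathbf T(U;2^i)$. By (F2), $U$ is globally Lipschitz.

By (F3), $U$ is affine, and therefore so is $w$. This contradicts Step 3. ∎

## 5. Proofs of the theorems

### Proof of Theorem A

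Let $r_j=2^{-j-1}R$ and $E_j=\mathbf E(r_j)$. Let $\ell_j$ be a minimizer, and put
$$A_j=\nabla\ell_j,\qquad b_j=\ell_j(x_0),\qquad P_j=E_j+|A_j|^{p-1},\qquad d_j=\mathfrak m(r_j)+\omega(r_j)P_j .$$
Lemma 1 gives $P_0\le C\,\mathbf T(u;R)$, $E_{j+1}\le CE_j$, $P_{j+1}\le CP_j$, and
$$|J(A_{j+1})-J(A_j)|+g_{|A_j|}\big(|b_{j+1}-b_j|/r_j\big)\le CE_j.\tag{5.1}$$
By monotonicity of $|\mu|$ and by (2.3),
$$\sum_{i\ge j}\mathfrak m(r_i)\le C\,\mathbf I(2r_j),\qquad\sum_{i\ge j}\omega(r_i)\le C\,\mathbf D(2r_j).\tag{5.2}$$

We claim that
$$E_j\le\tfrac13\max_{j-N\le i<j}E_i+C_1d_{j-N}\qquad(j\ge N).\tag{5.3}$$
If $\omega(r_{j-N})>\delta/2$, then $E_j\le CP_{j-N}\le Cd_{j-N}$. Otherwise Proposition 3 applies at radius $r_j$, with $\ell=\ell_j$ and any
$$M>\max_{j-N\le i\le j}E_i+\frac2\delta\big(\mathfrak m(r_{j-N})+\omega(r_{j-N})|A_j|^{p-1}\big).$$
Absorbing $E_j/4$ into the left side gives (5.3).

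Let $\tau=2^{-1/N}$. Then
$$E_j\le C_2\,\tau^j\Big(E_0+\sum_{i<j}\tau^{-i}d_i\Big).\tag{5.4}$$
For $j<N$ this follows from $E_{i+1}\le CE_i$. For $j\ge N$ we use induction. The first term on the right of (5.3) is at most two thirds of the right side of (5.4). The second is at most one third of it if $C_2\ge6C_1$.

Summing (5.4) gives $\sum_{i\le j}E_i\le C(E_0+\sum_{i<j}d_i)$. With (5.1) and (5.2),
$$P_j\le C\big(P_0+\mathbf I(R)\big)+C\sum_{i<j}\omega(r_i)P_i .$$
By the discrete Gronwall inequality, $\sup_jP_j\le G^{p-1}$, where $G^{p-1}$ denotes the right side of (1.1).

Hence $\sum d_j<\infty$ and $\sum E_j<\infty$. By (5.1), $A_j$ converges to a vector $A$ with $|A|\le G$. Since the $A_j$ are bounded, (5.1) and (G4) give $|b_{j+1}-b_j|=o(r_j)$. So $b_j\to b$ with $|b_j-b|=o(r_j)$.

Put $\ell(x)=b+A\cdot(x-x_0)$. Then $\Delta_{r_j}(\ell,\ell_j)\to0$, and so $E(r_j,\ell)\to0$. By Lemma 1(a) and (G4),
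$$r^{1-p}\langle|u-\ell|^{p-1}\rangle_r\to0.\tag{5.5}$$
This proves the expansion and (1.1).

For the last assertion, (5.1) and (G4) also give $|b_j-b|\le Cr_jG$. Hence $\langle|u-b|^{p-1}\rangle_r\le C(rG)^{p-1}$ for $r\le R/2$. Moreover $b=u(x_0)$ at every point of approximate continuity. Comparing these bounds at two points, we obtain locally
$$|u(x)-u(y)|\le C|x-y|\,(G(x)+G(y))\qquad\text{for a.e. }x,y.$$
The potential $\mathbf I(\cdot,R)$ is locally in $L^t$ for $t<n/(n-\beta)$. So $G\in L^q_{\rm loc}$ in the stated range, and Hajłasz's criterion [H] gives $u\in W^{1,q}_{\rm loc}$. The weak gradient equals the approximate gradient a.e. ∎

### Proof of Theorem B

(1) Fix a compact set $Q\subset\Omega$ and a small $R$. Then $G$ is bounded on $Q$. By (5.2), $\sum_id_i$ is bounded on $Q$, and $\sum_{i\ge j}d_i\to0$ uniformly on $Q$. By (5.4),
$$\sum_{i\ge j}E_i\le C\tau^jE_0+C\sum_{i\ge0}\tau^{(j-i)_+}d_i\to0\qquad\text{uniformly on }Q.$$
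Hence (5.5) holds uniformly for $x_0\in Q$. Write $\ell_{x_0}$ for the affine function there.

For $x,y\in Q$ and $r=|x-y|$, the mean of $|\ell_x-\ell_y|^{p-1}$ over $B_r(x)$ is then $o(r^{p-1})$, uniformly. Quasi-norms on the space of affine functions are equivalent, so
$$|\nabla\ell_x-\nabla\ell_y|+\frac{|\ell_y(y)-\ell_x(y)|}{|x-y|}=o(1)\qquad\text{as }|x-y|\to0.\tag{5.6}$$
Thus $x\mapsto\ell_x(x)$ is a $C^1$ representative of $u$.

Now let $\mu=f\in L^{n/\beta,1}$, after localization. Let $f^{**}(t)$ be the mean on $(0,t)$ of the decreasing rearrangement of $f$. Then
$$\mathbf I(x,r)\le C\int_0^{|B_r|}t^{\beta/n}f^{**}(t)\frac{dt}t,$$
which tends to $0$ uniformly in $x$.

(2) Here $d_j\le Cr_j^\sigma$, so (5.4) gives $\sum_{i\ge j}E_i\le Cr_j^{\alpha_1}$ with $\alpha_1=\alpha_1(N,\sigma)>0$. For bounded $b$ and $t\le1$ we have $ct^{p_+}\le g_b(t)\le Ct^{p_-}$. Use this, and take $\varepsilon$ in (G4) to be a small power of $r$. Then each $o(1)$ leading to (5.5) and (5.6) becomes $O(r^\alpha)$ for some $\alpha=\alpha(\alpha_1,p)>0$. ∎

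## 6. Sharpness and admissible coefficients

### Proof of Proposition C

Let
$$L(r)=\log(16+1/r),\qquad\phi=\log L,\qquad u(x)=x_1\phi(|x|).$$
Then $u\in W^{1,p}_{\rm loc}\cap L^{p-1}_{sp}$ and $r|\phi'|+r^2|\phi''|\le C/L(r)$. For small $r=|x|$ it follows that $|\nabla u(x)|\simeq\phi(r)$, which is unbounded.

Put $\epsilon=\beta/(2p_+)$. We claim that
$$\frac{|u(x+z)-u(x)-\nabla u(x)\cdot z|}{|z|}\le\zeta(|z|),\qquad\zeta(\rho):=\frac C{L(r)}\min\Big\{\frac\rho r,\Big(\frac\rho r\Big)^\epsilon\Big\}.$$
For $|z|\le r/2$ this is Taylor's formula. For $|z|>r/2$, put $t=|x+z|\le3|z|$. The numerator is at most $t|\phi(t)-\phi(r)|+C|z|/L(r)$. If $t\le r$, then $t|\phi(t)-\phi(r)|\le Cr/L(r)$. If $t\ge r$, then $|\phi(t)-\phi(r)|\le C(t/r)^\epsilon/L(r)$, because $L(r)\le L(t')(1+\log(t'/r))$ for $t'\ge r$. This proves the claim.

Subtract the odd function $J(-\nabla u(x)\cdot z)$ and use (G1)–(G3). Uniformly in $\eta>0$,
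$$\Big|\int_{|z|>\eta}\frac{J(u(x)-u(x+z))}{|z|^{n+sp}}dz\Big|\le C\int_0^\infty g_{\phi(r)}(\zeta(\rho))\frac{d\rho}{\rho^{1+\beta}}\le C\frac{\phi(r)^{p-2}}{r^\beta L(r)}.$$
The same estimate shows that the principal value exists for $x\neq0$. By dominated convergence, $\mathcal L_1u=f$ weakly near $0$, with $|f|$ bounded by a multiple of the right side. Finally,
$$\int_0^1\Big(\frac{\phi(r)^{p-2}}{L(r)}\Big)^q\frac{dr}r<\infty\qquad\text{for every }q>1,$$
so $f\in L^{n/\beta,q}$ for every $q>1$. ∎

### Coefficients

The $x$-marginal of $\pi_{x_0,r}$ is uniform on $B_r(x_0)$. The $y$-marginal has density at most $Cr^\beta(r+|y-x_0|)^{-n-\beta}$. A dyadic decomposition therefore gives
$$\omega(x_0,r)\le C\sum_{i\ge0}2^{-i\beta/2}\,\varpi(x_0,2^ir)$$
in each of the following cases:

* $a$ is arbitrary, and $\varpi(x_0,r)$ is its oscillation on $B_r(x_0)^2$;
* $a(x,y)=\frac12(b(x)+b(y))$, and $\varpi(x_0,r)=\langle|b-\langle b\rangle_r|^2\rangle_r^{1/2}$.

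Since $\varpi$ is bounded, the hypothesis on $\mathbf D$ in Theorem B holds whenever $\int_0^r\varpi(x_0,\rho)\,d\rho/\rho\to0$ locally uniformly. The first case covers Dini continuous coefficients. The second is the summability condition of [MS], needed here only for the exponent $2$. It holds, for example, when $\nabla b\in L^{n,1}_{\rm loc}$.
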